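\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage{tcolorbox}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\ALG}{\mathsf{ALG}}
\newcommand{\Vote}{\mathsf{Vote}}
\newcommand{\capq}{\mathsf{cap}_q}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\newtheorem{mtheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]

\title{Worst-Case to Average-Case Reductions\\ for Matrix Multiplication, at Capacity and Beyond}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that an algorithm runs in time $T$ and gets a $1/q+\eps$ fraction of the entries right when multiplying random $n\times n$ matrices over $\F_q$. We show that every product can then be computed exactly in randomized time
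\[
O\Big(T\cdot\frac{\log q}{\eps\log(1+q\eps)}\Big).
\]
The best previous bound was $\widetilde O(T/\eps^2)$. Ours loses no logarithmic factors, and it is $O(T/\eps)$ over large fields. The overhead is the inverse of the Shannon capacity of the corresponding noisy channel. For rectangular products the number of calls attains the capacity with leading constant $1$, and we prove a matching conditional converse for black-box reductions.

We then go past the black-box limit for algebraic algorithms. An arithmetic circuit that is bilinear, or has low degree compared with $q$, and is correct on just a $q^{-n^2/64}$ fraction of its inputs already needs $n^\omega/16$ multiplications, where $\omega$ is the worst-case exponent. This success rate is optimal up to the constant $64$. Earlier reductions preserve the exponent only for success rates $n^{-o(1)}$.
\end{abstract}

\tableofcontents

\section{Introduction}

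A fast algorithm that is usually wrong may still be useful, provided that its mistakes can be repaired cheaply. Worst-case to average-case reductions carry out such repairs, and their overhead measures how much an unreliable algorithm is worth.

Take matrix multiplication over a finite field $\F=\F_q$. We are given an algorithm $\ALG$ with running time $T=T(n)\ge n^2$. On random $A,B\in\F^{n\times n}$ it returns $AB$ with some small probability $\alpha$, or perhaps it only predicts the entries of $AB$ slightly better than chance. We ask two questions. What is the least overhead needed to multiply all matrices exactly? And how small can $\alpha$ be if the exponent of the running time is to be preserved?

\paragraph{Background and context.}
Blum, Luby and Rubinfeld~\cite{BLR93} treated success rates close to $1$. Asadi, Golovnev, Gur and Shinkar~\cite[Theorem~1]{AGGS22} handled every $\alpha>0$ over prime fields. Their overhead is $\exp(O(\log^5(1/\alpha)))$ for $q\le 2/\alpha$, and $O(\alpha^{-4})$ otherwise. Hirahara and Shimizu~\cite{HS23} lowered it to $\alpha^{-1}\mathrm{polylog}(1/\alpha)$.

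Gola, Shinkar and Singh~\cite{GSS24} considered algorithms that get only some entries right. Reductions from a $1/q+\eps$ fraction of correct entries, for prime $q$, were given in~\cite{HS25a,HS25b,SS25,VZ25}. Each of these is non-uniform, or has overhead at least exponential in $1/\eps$, or uses a cryptographic assumption.

The strongest earlier results, and the closest to ours, are due to Couteau, Melissaris and Sajith~\cite{CMS26}. Using a random walk with rank-one steps, they obtain time $O(T/\alpha)$ from success rate $\alpha$. From a $1/q+\eps$ fraction of correct entries they obtain time $\widetilde O(T/\eps^2)$, where $\widetilde O$ hides factors polylogarithmic in $n$, $q$ and $1/\eps$. Both reductions are uniform and work over every finite field. Our first two theorems use their walk.

\subsection{Our contribution}

We work in the word RAM model. A field element occupies $O(1)$ words, and field operations and uniform sampling have unit cost. Implicit constants are absolute unless we say otherwise.

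\subsubsection{Reductions at capacity}

One hypothesis covers both settings above. We let $\ALG$ output a matrix over $\F\cup\{\bot\}$, where $\bot$ marks an unanswered entry. We call $\ALG$ an \emph{$(\alpha,\beta)$-algorithm} if
\[
\Pr[\ALG(A,B)_{ij}\ne\bot]\ge\beta
\qquad\text{and}\qquad
\Pr[\ALG(A,B)_{ij}=(AB)_{ij}\mid \ALG(A,B)_{ij}\ne\bot]\ge\alpha ,
\]
over uniform $A,B\in\F^{n\times n}$, uniform $i,j\in[n]$, and the coins of $\ALG$. Its errors may be arbitrarily correlated with the input and with each other. The $q$-ary symmetric channel that delivers a symbol with probability $\beta$, and is then correct with probability $\alpha$, has capacity
\[
\capq(\alpha,\beta)=\beta\Big(\alpha\log_q(q\alpha)+(1-\alpha)\log_q\frac{q(1-\alpha)}{q-1}\Big).
\]

\begin{restatable}{mtheorem}{thmmain}\label{thm:main}
Let $\F=\F_q$ be a finite field, $\alpha\in(1/q,1]$, $\beta\in(0,1]$ and $\delta\in(0,1/2)$. Suppose that $\ALG$ is an $(\alpha,\beta)$-algorithm with running time $T(n)$. Then there is a randomized algorithm that runs in time
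\[
O\Big(\frac{T(n)\log(1/\delta)}{\capq(\alpha,\beta)}\Big)
\]
and, for \emph{every} $A,B\in\F^{n\times n}$, outputs $AB$ with probability at least $1-\delta$. The reduction is uniform and uses $\ALG$ as a black box.
\end{restatable}

For $\alpha=1/q+\eps$ and $\beta=1$ the capacity is $\Theta(\eps\log_q(1+q\eps))$, by Lemma~\ref{lem:cap}. For constant $\delta$ the overheads compare as follows.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{lcc}
range & \cite{CMS26} & Theorem~\ref{thm:main}\\ \hline
all $q$ and $\eps$ & $\widetilde O(\eps^{-2})$ & $O(\eps^{-2})$\\
$\eps\le 1/q$ & $\widetilde O(\eps^{-2})$ & $O(\eps^{-2}\,q^{-1}\log q)$\\
$\eps\ge q^{-0.99}$ & $\widetilde O(\eps^{-2})$ & $O(\eps^{-1})$
\end{tabular}
\end{center}
For example, getting $51\%$ of the entries of a random product over $\F_2$ right takes as long as worst-case matrix multiplication, up to a constant factor.

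The theorem also contains the $O(T/\alpha)$ bound. Suppose that $\ALG$ returns the whole product with probability $\alpha$. Run up to $\lceil\log_2(4/\alpha)\rceil$ rounds of Freivalds' test~\cite{Fre77}, and erase the output at the first failure. This gives a $(4/5,\alpha)$-algorithm, whose capacity is $\Omega(\alpha)$. The expected extra cost is $O(n^2)$ on a uniform input, and all our calls are on uniform inputs.

\subsubsection{The leading constant and lower bounds}

Each call returns $n^2$ symbols, so the channel analogy predicts $k^2/\capq(\alpha,\beta)$ calls for a product with $k^2n^2$ entries. This is achievable.

\begin{restatable}{mtheorem}{thmrate}\label{thm:rate}
Fix $q$, $\alpha>1/q$, $\beta>0$ and $\eta>0$, and let $k$ be a sufficiently large constant. Given any $(\alpha,\beta)$-algorithm for $n\times n$ matrices, one can multiply every $A\in\F^{kn\times n}$ and $B\in\F^{n\times kn}$, with success probability at least $2/3$, using at most $(1+\eta)k^2/\capq(\alpha,\beta)$ calls and $O(n^2)$ other operations. The implicit constant depends on the fixed parameters.
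\end{restatable}

A converse has to be conditional, since matrix multiplication might take quadratic time. A \emph{black-box reduction} is a randomized oracle algorithm that receives two matrices of some fixed shape, makes at most $m$ calls on $n\times n$ inputs, and performs at most $\tau$ other operations. It must succeed with probability at least $2/3$ for every input and every deterministic oracle in a given class. We show how to remove the oracle from such a reduction.

\begin{restatable}{mtheorem}{thmlower}\label{thm:lower}
A black-box reduction yields an algorithm without an oracle that runs in time $\tau+\widetilde O(mn^2)$ and has the following success probability on every input.
\begin{enumerate}
\item If the reduction works for all oracles that return the product on at least an $\alpha\ge q^{-2n^2}$ fraction of the inputs, and $m\le 1/(12\alpha)$, then the probability is at least $1/2$.
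\item If the reduction works for all $(\alpha,\beta)$-algorithms, where $\alpha>1/q$ and $\beta\ge q^{-n^2}$, then the probability is at least $\frac1{48}q^{-I-14\sqrt I}$, where $I=mn^2\capq(\alpha,\beta)$.
\end{enumerate}
\end{restatable}

By the first item, a reduction needs $\Omega(1/\alpha)$ calls unless it can do without the oracle. This matches the bound of~\cite{CMS26} for exact outputs, and it matches Theorem~\ref{thm:main} in the last row of the table.

For the second item, let the product have $M$ entries. A reduction with $(1-\eta)M/(n^2\capq(\alpha,\beta))$ calls would let us find every product, with no oracle, with probability $q^{-(1-\eta)M-O(\sqrt M)}$. A blind guess achieves $q^{-M}$. So the number of calls in Theorems~\ref{thm:main} and~\ref{thm:rate} is optimal, for constant $\delta$, assuming that blind guessing cannot be beaten by a factor $q^{\Omega(M)}$ in time $\tau+\widetilde O(mn^2)$. This assumption is stronger than worst-case hardness.

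\subsubsection{Exponentially small success rates}

Because of the factor $1/\alpha$, black-box reductions preserve the exponent only when $\alpha\ge n^{-o(1)}$. For algebraic algorithms we remove this factor by looking inside the algorithm. We count only the multiplication gates of an arithmetic circuit; additions and multiplications by constants are free. Let $\omega$ be the exponent of matrix multiplication over $\F_q$.

\begin{restatable}{mtheorem}{thmalg}\label{thm:alg}
Let $\Phi$ be an arithmetic circuit over $\F_q$ with $s$ multiplication gates such that $\Pr[\Phi(A,B)=AB]\ge\alpha>0$ for uniform $A,B\in\F_q^{n\times n}$. Assume that the outputs of $\Phi$ are bilinear in $(A,B)$, or that $q\ge3$ and they have degree at most $q^{3/4}$. Then, for some
\[
n'\ge n-4\sqrt{\log_q(1/\alpha)},
\]
multiplication of $n'\times n'$ matrices has tensor rank at most $2s$ over the algebraic closure of $\F_q$. In particular, if $\alpha\ge q^{-n^2/64}$, then $s\ge n^\omega/16$.
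\end{restatable}

Thus, over a fixed field, such circuits of size $n^{c+o(1)}$ with success rate $q^{-n^2/64}$ give \emph{deterministic} worst-case algorithms with running time $O(n^{c+\eta})$ for every $\eta>0$. The bilinear case holds over every finite field, including $\F_2$, and it is the class to which Strassen's algorithm and its successors belong.

The range of $\alpha$ is optimal up to the constant $64$, because for even $n$ the zero circuit succeeds with probability at least $q^{-3n^2/4}$ (compare~\cite{KMZ20}). Indeed, $\rk A\le n/2$ with probability at least $q^{-n^2/4}$, and then $AB=0$ with probability at least $q^{-n^2/2}$.

\subsection{Open problems}

We do not know whether the degree hypothesis in Theorem~\ref{thm:alg} can be dropped. Over $\F_2$, even the case $\alpha=1$ would show that Boolean circuits have the same exponent as bilinear algorithms. We also do not know whether $1/64$ can be replaced by every constant below $3/4$, or whether the capacity lower bound over small fields follows from worst-case hardness alone.

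\section{Technical overview}

\subsection{The challenge: from a random walk to a noisy channel}

Adding rank-one matrices to $X$ and $Y$ changes $XY$ by a matrix that is computable in time $O(n^2)$. Low-rank shifts were used in~\cite{AGGS22}, and~\cite{CMS26} iterate them to get a walk on an expander. Each call to $\ALG$ along the walk gives a vote for every entry of $XY$. A Hoeffding bound and a union bound show that $O(\eps^{-2}\log(nq))$ votes suffice.

This analysis loses in two places. First, a wrong value has probability at most $1/q$, so its vote count should have a Poisson tail. Such tails fail for general expanders, because the walk may linger in a small set. Here the second eigenvalue is also $1/q$, which is just small enough. Second, the union bound over entries costs a factor $\log n$. We stop voting when each entry has a small constant error probability, and correct the remaining errors with a code. Encoding the rows of $A$ and the columns of $B$ turns $AB$ into a tensor codeword, an idea of~\cite{HS25a}. With Spielman's codes~\cite{Spi96} this takes time $O(n^2)$.

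For the leading constant, we take several steps before each call. The errors at a fixed position then become statistically close to those of a memoryless channel. We replace voting, which is a repetition code, by a random linear code, as in Forney's concatenation~\cite{For66}.

\subsection{Beyond black-box reductions}

The inputs on which a circuit is correct form an algebraic variety. Counting points shows that its codimension $g$ is $O(\log_q(1/\alpha))$. We expand the circuit to second order at a smooth point of this variety. This gives a bilinear algorithm that agrees with $\tr(ABC)$ whenever $A$, $B$ and $C$ lie in three subspaces of codimension at most $g$. These steps adapt the arguments that relate analytic rank to slice rank~\cite{CM21,AKZ21}.

It remains to find a full matrix multiplication inside the three subspaces, although $g$ may be a constant fraction of $n^2$. After a generic change of bases, we can prescribe a central block of side $n-2\lfloor\sqrt g\rfloor$ and meet all the linear constraints by adjusting entries outside it. The adjustments can be arranged in block triangular form, where they do not affect the trace.

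\section{Probability and coding toolbox}

By concavity of the logarithm,
\begin{equation}\label{eq:concave}
\frac{y}{q-1}\le\frac{\ln(1+y)}{\ln q}\le\frac32\ln(1+y)\qquad\text{for }0\le y\le q-1 .
\end{equation}

\begin{lemma}\label{lem:cap}
If $\alpha=1/q+\eps$ with $\eps>0$, then
$\frac12\beta\eps\log_q(1+q\eps)\le\capq(\alpha,\beta)\le3\beta\eps\log_q(1+q\eps)$.
In particular, $\capq(\alpha,\beta)\ge\beta\eps^2/2$.
\end{lemma}

\begin{proof}
We may take $\beta=1$. With $x=q\eps$,
\[
\capq(\alpha,1)\ln q=\frac{1+x}{q}\ln(1+x)+(1-\alpha)\ln\Big(1-\frac{x}{q-1}\Big).
\]
Since $y-1\le y\ln y\le y(y-1)$, the last term lies between $-\eps$ and $-\eps+\eps x/(q-1)$. The upper bound follows from $\ln(1+x)\le x$ and~\eqref{eq:concave}. The lower bound follows from $(1+x/2)\ln(1+x)\ge x$. The final claim follows from~\eqref{eq:concave}.
\end{proof}

\subsection{Concentration for the rank-one walk}

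A state of the walk is a triple $Z=(X,Y,\xi)$, where $X,Y\in\F^{n\times n}$ and $\xi$ ranges over a finite set of random strings. One step leads to
\[
(X+uv^\top,\;Y+u'v'^\top,\;\xi'),
\]
where $u,v,u',v'\in\F^n$ and $\xi'$ are uniform and independent. Let $P$ be the transition operator. Expectations and inner products refer to the uniform distribution on states.

\begin{lemma}[\cite{CMS26}]\label{lem:spectrum}
The operator $P$ is self-adjoint and fixes the constants. Its eigenvalues on functions of mean zero lie in $[0,1/q]$.
\end{lemma}

\begin{proof}
Functions whose average over $\xi$ vanishes identically are sent to zero. Their orthogonal complement has the orthogonal basis $\psi(\tr(M^\top X)+\tr(M'^\top Y))$, where $\psi$ is a fixed nontrivial additive character of $\F$. Since $\E\,\psi(u^\top Mv)=\Pr[Mv=0]$, such a function has eigenvalue $q^{-\rk M-\rk M'}$.
\end{proof}

The second item below supplies the Poisson tail. Its proof compares the walk with a chain that either stays put or resamples, as in Le\'on and Perron~\cite{LP04}.

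\begin{lemma}\label{lem:conc}
Let $Z_1,\dots,Z_m$ be the walk started at a uniform state.
\begin{enumerate}
\item For every real function $f$, we have $\Var\big(\sum_t f(Z_t)\big)\le3m\,\E[f^2]$.
\item If $0\le g<q$ and $\E\big[\frac{g-1}{q-g}\big]\le0$, then $\E\big[\prod_t g(Z_t)\big]\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:spectrum}, the covariance of $f(Z_t)$ and $f(Z_{t+j})$ is at most $q^{-j}\E[f^2]$. Summing gives the first item.

For the second, the identity $\frac{(q-1)g}{q-g}=1+q\frac{g-1}{q-g}$ gives $(q-1)\E[\frac g{q-g}]\le1$. For every real function $\phi$, Lemma~\ref{lem:spectrum} and the Cauchy--Schwarz inequality give
\begin{align*}
\langle\sqrt g\phi,P\sqrt g\phi\rangle
&\le\frac1q\E[g\phi^2]+\frac{q-1}q\big(\E[\sqrt g\phi]\big)^2\\
&\le\frac1q\E[g\phi^2]+\frac{q-1}q\,\E\Big[\frac g{q-g}\Big]\E[(q-g)\phi^2]\;\le\;\E[\phi^2].
\end{align*}
So the positive semidefinite operator $Q=\sqrt gP\sqrt g$ has norm at most $1$. Hence
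$\E[\prod_t g(Z_t)]=\langle\sqrt g,Q^{m-1}\sqrt g\rangle\le\E[g]$.
Finally, $\E[g]\le1$ by Jensen's inequality, since $(y-1)/(q-y)$ is convex on $[0,q)$.
\end{proof}

\subsection{Linear-time correction lemma}

We need Spielman's codes~\cite{Spi96} over an arbitrary field, with constants that do not depend on the field. Appendix~\ref{app:codes} proves this version.

\begin{lemma}\label{lem:code}
For every $\eta>0$ there is $\rho>0$ such that the following holds for all $\F$ and $\ell$. One can sample a linear map $G\colon\F^\ell\to\F^{\ell'}$ with $\ell'\le(1+\eta)\ell$, together with a decoder. Sampling, encoding and decoding take time $O_\eta(\ell)$. With probability at least $0.99$, the decoder recovers every $x$ from every word that differs from $Gx$ in at most $\rho\ell$ places.
\end{lemma}

\begin{lemma}\label{lem:tensor}
Suppose that the sampling in Lemma~\ref{lem:code} succeeds. Let $A\in\F^{\ell\times n}$ and $B\in\F^{n\times\ell}$. Given a matrix that differs from $(GA)(BG^\top)$ in at most $\rho^2\ell^2$ entries, one can compute $AB$ in time $O_\eta(\ell^2)$.
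\end{lemma}

\begin{proof}
At most $\rho\ell$ columns contain more than $\rho\ell$ errors. Decoding every column therefore gives $ABG^\top$, except in at most $\rho\ell$ columns. Decoding every row of the result gives $AB$.
\end{proof}

\section{Worst-case to average-case reductions at capacity}

Let $\ALG$ be an $(\alpha,\beta)$-algorithm. Let $\alpha^*\ge\alpha$ and $\beta^*\ge\beta$ be the actual values of the two probabilities in the definition. Arithmetic involving $\bot$ returns $\bot$.

We begin with a standard symmetrization. On input $(X,Y)$, the algorithm $\ALG^*$ applies independent random cyclic shifts to the rows of $X$ and the columns of $Y$, and multiplies $X$ by a uniform $\lambda\in\F\setminus\{0\}$. It runs $\ALG$, undoes the shifts, and divides by $\lambda$.

If $(X,Y)$ is uniform, then the input to $\ALG$ is uniform and independent of $\lambda$ and the shifts. Hence, at each fixed position, the error $\ALG^*(X,Y)-XY$ has the distribution $\nu$ given by
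\begin{equation}\label{eq:nu}
\nu(\bot)=1-\beta^*,\qquad \nu(0)=\beta^*\alpha^*,\qquad
\nu(a)=\beta^*\frac{1-\alpha^*}{q-1}\le\frac{\beta^*}{q}\quad(a\in\F\setminus\{0\}).
\end{equation}
From now on, the component $\xi$ of a state holds the coins of $\ALG^*$.

\subsection{Recovering most entries of a random product}

Write $\eps=\alpha-1/q$ and $x=q\eps\le q-1$. Let $c$ be a large constant.

\begin{tcolorbox}[title={Algorithm 1: $\Vote$}]
\textbf{Input:} $X,Y\in\F^{n\times n}$. \qquad \textbf{Output:} an estimate of $XY$.
\begin{enumerate}
\item Set $m=\big\lceil c\ln q/(\beta\eps\ln(1+x))\big\rceil$. Run the walk $Z_t=(X_t,Y_t,\xi_t)$ for $t\in[m]$, starting from $(X_1,Y_1)=(X,Y)$ and a uniform $\xi_1$.
\item Maintain $\Delta_t=X_tY_t-XY$, using $\Delta_{t+1}=\Delta_t+u(v^\top Y_t)+(X_{t+1}u')v'^\top$.
\item Compute the votes $C_t=\ALG^*(X_t,Y_t;\xi_t)-\Delta_t$.
\item At each position, output a field element that occurs there most often in $C_1,\dots,C_m$.
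\end{enumerate}
\end{tcolorbox}

\begin{lemma}\label{lem:vote}
For every $\gamma>0$ there is a constant $c=c(\gamma)$ such that, for uniform $(X,Y)$, each entry of $\Vote(X,Y)$ is wrong with probability at most $\gamma$.
\end{lemma}

\begin{proof}
Fix a position. The error of $C_t$ at this position is a function $e(Z_t)$ of the state, and it has distribution $\nu$. Let $N$ count the times $t$ with $e(Z_t)\ne\bot$, and let $N_a$ count those with $e(Z_t)=a$. Set $\theta=1/q+\eps/2$. The output is correct if $N_0>\theta N$ and $N_a<\theta N$ for all $a\in\F\setminus\{0\}$.

\emph{Enough votes are cast.} We have $m\beta\ge c$. By Lemma~\ref{lem:conc} and Chebyshev's inequality,
\[
\Pr[N<\beta m/2]\le 12/(m\beta^*)\le12/c .
\]

\emph{The right value gets many votes.} The function $f=\mathbf 1[e=0]-\theta\,\mathbf 1[e\ne\bot]$ has mean $\beta^*(\alpha^*-\theta)$, and $\E[f^2]\le2\beta^*\alpha^*$. The ratio $y/(y-\theta)^2$ is decreasing for $y>\theta$. So Lemma~\ref{lem:conc} and Chebyshev's inequality give
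\[
\Pr[N_0\le\theta N]\le\frac{6\alpha^*}{m\beta^*(\alpha^*-\theta)^2}
\le\frac{24\alpha}{m\beta\eps^2}
\le\frac{24}c\cdot\frac{(1+x)\ln(1+x)}{x\ln q}
\le\frac{24}c\cdot\frac{1+\ln q}{\ln q}\le\frac{60}c .
\]

\emph{Each wrong value gets few votes.} Fix $a\ne0$. Put $h=x/40$ and $h'=h/(q-1-2h)$. Define $g=1$ when $e=\bot$, $g=1+h$ when $e=a$, and $g=1-h'$ otherwise. Then $0<g<q$, and by~\eqref{eq:nu},
\[
\E\Big[\frac{g-1}{q-g}\Big]\le\frac{\beta^*}q\Big(\frac h{q-1-h}-\frac{(q-1)h'}{q-1+h'}\Big)\le0 .
\]
The last step holds because the two fractions in parentheses have reciprocals $\frac{q-1}h-1$ and $\frac{q-1}h-2+\frac1{q-1}$. Lemma~\ref{lem:conc} now gives $\E[\prod_tg(Z_t)]\le1$.

Let $L=\ln(1+h)$. We have $\ln(1-h')\ge-h'/(1-h')=-h/(q-1-3h)$ and $1-\theta\le(q-1)/q$. Thus, if $N_a\ge\theta N$, then
\begin{align*}
\ln\prod_tg(Z_t)
&\ge N\Big(\theta L-\frac{(1-\theta)h}{q-1-3h}\Big)
\ge\frac Nq\Big(\Big(1+\frac x2\Big)L-h-\frac{6h^2}{q-1}\Big)\\
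&\ge\frac{NL}q\Big(\frac x2-10h\Big)=\frac{N\eps L}4 .
\end{align*}
The second inequality uses $1/(1-y)\le1+2y$ for $y=3h/(q-1)\le1/2$. The third uses $h\le(1+h)L$, and $h/(q-1)\le\frac32L$ from~\eqref{eq:concave}.

By concavity, $L\ge\ln(1+x)/40$. So if also $N\ge\beta m/2$, then $\prod_tg(Z_t)\ge q^{c/320}$. By Markov's inequality this happens with probability at most $q^{-c/320}$.

A union bound over $a$ shows that the entry is wrong with probability at most $72/c+q^{1-c/320}$. For large $c$ this is at most $\gamma$, for all $q\ge2$.
\end{proof}

\subsection{Reduction for square matrices}

\thmmain*

\begin{proof}
Take $\rho$ from Lemma~\ref{lem:code} with $\eta=1$, and apply Lemma~\ref{lem:vote} with $\gamma=\rho^2/160$. Step~2 below is the self-correction of~\cite{BLR93}.

\begin{tcolorbox}[title={Algorithm 2: Worst-case matrix multiplication}]
\textbf{Input:} $A,B\in\F^{n\times n}$. \qquad \textbf{Output:} $AB$.
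\begin{enumerate}
\item Sample $G$ with $\ell=n$, padded with zeros to length $2n$. Split $GA$ into $n\times n$ blocks $A_1,A_2$, and split $BG^\top$ into $n\times n$ blocks $B_1,B_2$.
\item Sample uniform $R,S\in\F^{n\times n}$. For $i,j\in\{1,2\}$, estimate $A_iB_j$ by
\[
\Vote(A_i+R,B_j+S)-\Vote(A_i+R,S)-\Vote(R,B_j+S)+\Vote(R,S).
\]
\item Assemble the four estimates and decode them by Lemma~\ref{lem:tensor}.
\end{enumerate}
\end{tcolorbox}

\paragraph{Correctness:}
Each of the $16$ calls to $\Vote$ has a uniform input. So the assembled matrix has at most $16\gamma n^2=\rho^2n^2/10$ errors in expectation. By Markov's inequality and Lemmas~\ref{lem:code} and~\ref{lem:tensor}, the output is $AB$ with probability at least $0.89$.

\paragraph{Running time:}
By Lemma~\ref{lem:cap}, $m=O(1/\capq(\alpha,\beta))$. Each step of the walk takes one call and $O(n^2)$ other operations. The most frequent vote at a position is found by hashing in expected time $O(m)$. The expected total is therefore $O(mT(n))$. Aborting after $20$ times this bound leaves a success probability of at least $0.84$. We repeat $O(\log(1/\delta))$ times and return the majority output.
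\end{proof}

\subsection{Reduction with the optimal leading constant}

\thmrate*

\begin{proof}
Choose $\eta'>0$ with $(1+\eta')^4<1+\eta$. Choose $\alpha'\in(1/q,\alpha)$ and $\beta'\in(0,\beta)$ so that $\kappa=\capq(\alpha',\beta')$ is at least $\capq(\alpha,\beta)/(1+\eta')$. Set
\[
k'=\lceil(1+\eta')k\rceil,\qquad m=\lceil(1+\eta')k'/\kappa\rceil,
\]
and choose $r\ge1$ with $m(q+1)q^{-r}\le1/k$. Take $G$ and $\rho$ from Lemma~\ref{lem:code} with parameter $\eta'$ and $\ell=kn$. After padding with zeros, $GA$ consists of $n\times n$ blocks $A_1,\dots,A_{k'}$, and $BG^\top$ consists of blocks $B_1,\dots,B_{k'}$. Put $B_0=0$.

\begin{tcolorbox}[title={Algorithm 3: Multiplication at capacity}]
\begin{enumerate}
\item Sample uniform $M\in\F^{m\times k'}$ and $R,S\in\F^{n\times n}$. Put $X_i=R+\sum_aM_{ia}A_a$ for $i\in[m]$, and $Y_j=B_j+S$ for $0\le j\le k'$.
\item For each $(i,j)$, independently walk $r$ steps from $(X_i,Y_j)$. Compute only the final vote $C_{ij}$ for $X_iY_j$, as in Algorithm~1.
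\item For each $j$ and each position $p\in[n]^2$, find $(z,z_0)\in\F^{k'}\times\F$ such that $Mz+z_0\mathbf 1$ agrees with $(C_{ij}[p])_{i\in[m]}$ as often as possible. Take $z_a$ as the estimate of $(A_aY_j)[p]$.
\item Estimate each $A_aB_j=A_aY_j-A_aY_0$, and decode by Lemma~\ref{lem:tensor}.
\end{enumerate}
\end{tcolorbox}

\paragraph{Correctness:}
Fix $j$ and $p$. The true values $((X_iY_j)[p])_i$ form the word $Mz+z_0\mathbf 1$ with $z_a=(A_aY_j)[p]$ and $z_0=(RY_j)[p]$. Let $e\in(\F\cup\{\bot\})^m$ be the vector of errors in the votes. Step~3 can return a wrong $z$ only if some word $Mw+w_0\mathbf 1$ with $w\ne0$ agrees with $e$ at least as often as the zero word does. This event depends only on $(M,e)$.

First suppose that $e$ has distribution $\nu^m$ and is independent of $M$. By Hoeffding's inequality, except with probability $\exp(-\Omega(m))$, the vector $e$ has $N\ge\beta'm$ coordinates other than $\bot$, and at least $\alpha'N$ of them are zero. Fix such an $e$. For $w\ne0$ the word $Mw+w_0\mathbf 1$ is uniform. By the Chernoff bound, it agrees with $e$ in at least $\alpha'N$ places with probability at most $q^{-N\capq(\alpha',1)}\le q^{-\kappa m}$. The union bound over $(w,w_0)$ gives $q^{k'+1-\kappa m}\le q^{1-\eta'k'}$.

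Now consider the actual distribution. Given $M,R,S$, the coordinates of $e$ are independent. Moreover, $e_i=b$ with probability $(P^rf_b)(X_i,Y_j)$, where $f_b$ is the indicator that $\ALG^*$ has error $b$ at $p$. Each pair $(X_i,Y_j)$ is uniform, so Lemma~\ref{lem:spectrum} gives
\[
\E\,\big|(P^rf_b)(X_i,Y_j)-\nu(b)\big|\le\|P^r(f_b-\E f_b)\|_2\le q^{-r}.
\]
Summing over $i$ and $b$, the distribution of $(M,e)$ is within statistical distance $m(q+1)q^{-r}\le1/k$ of the one just analysed.

Thus Step~3 errs at $(j,p)$ with a probability that tends to $0$ as $k\to\infty$, uniformly in $n$ and $\ALG$. Since $\rho$ does not depend on $k$, for large $k$ the expected number of wrong entries in Step~4 is at most $\rho^2(kn)^2/10$. The output is then $AB$ with probability at least $0.89$.

\paragraph{Running time:}
The number of calls is $m(k'+1)\le(1+o(1))(1+\eta')^4k^2/\capq(\alpha,\beta)$ as $k\to\infty$. This is within the stated bound for large $k$. Since $q,k',m,r$ are constants, the remaining work, including the exhaustive search in Step~3, is $O(n^2)$.
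\end{proof}

\section{Impossibility of better black-box reductions}

The first argument below is a simple instance of the query lower bounds for hardness amplification; compare~\cite{SV10}. The second is the change of measure behind the strong converse to the channel coding theorem~\cite{Wol57}.

\thmlower*

\begin{proof}
Fix the input of the reduction.

For the first item, let $S$ be a uniformly random set of $\lceil\alpha q^{2n^2}\rceil$ pairs of matrices. Consider the oracle that returns the product on $S$ and zero elsewhere. With this oracle the reduction succeeds with probability at least $2/3$. Now run the reduction answering every call by zero. This run is independent of $S$, so it queries a point of $S$ with probability at most $2\alpha m\le1/6$. Otherwise the two runs coincide. Hence the run with zero answers succeeds with probability at least $1/2$.

For the second item, let $\nu$ be as in~\eqref{eq:nu} with $\alpha^*=\alpha$ and $\beta^*=\beta$. Choose an oracle by adding an independent error with distribution $\nu$ to each entry of each of the $q^{2n^2}$ products. A binomial variable with mean greater than $1$ is at least its mean with probability at least $1/4$~\cite{GM14}. Apply this first to the number of answered entries, and then to the number of correct ones among them. It follows that the oracle is an $(\alpha,\beta)$-algorithm with probability at least $1/16$. So the reduction succeeds with probability at least $1/24$.

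Equivalently, we may sample error matrices $E_1,\dots,E_m$ in advance and use $E_t$ for the $t$-th distinct query. Let $\nu_0$ be the distribution that equals $\bot$ with probability $1-\beta$ and is otherwise uniform in $\F$. If the errors are drawn from $\nu_0$, then the answers to distinct queries themselves have independent entries with distribution $\nu_0$. Our algorithm runs the reduction with such answers, and stores them in case a query is repeated. It needs no oracle.

Let $y=\nu/\nu_0\le q$, and let $\Lambda$ be the sum of $\log_qy$ over the $mn^2$ error entries. Under $\nu$, its mean is $I$. To bound its variance we use
\[
y\ln^2y\le(2+\max\{0,\ln y\})(y\ln y-y+1).
\]
With $y=e^t$, this says $(t-2)e^t+t+2\ge0$ for $t\ge0$, and $e^{-t}\ge1-t+t^2/2$ for $t\le0$. Both follow from the power series. Since $\E_{\nu_0}[y]=1$, we obtain
\[
\E_\nu[\log_q^2y]=\frac{\E_{\nu_0}[y\ln^2y]}{\ln^2q}\le\frac{2+\ln q}{\ln q}\,\capq(\alpha,\beta)\le4\,\capq(\alpha,\beta).
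\]
So $\Var\Lambda\le4I$, and $\Pr_\nu[\Lambda>I+14\sqrt I]\le1/49$. The event that the reduction succeeds and $\Lambda\le I+14\sqrt I$ therefore has probability at least $1/48$ under $\nu$. Passing to $\nu_0$ multiplies the probability of each outcome by $q^{-\Lambda}$, which gives the claim.
\end{proof}

\section{Worst-case to average-case reductions for arithmetic circuits}

Let $\K$ be the algebraic closure of $\F_q$. The tensor rank of a trilinear form is the least number of products of three linear forms, one in each argument, that sum to it. Matrix multiplication corresponds to the form $\tr(ABC)$.

\thmalg*

Put $\Psi(A,B)=\Phi(A,B)-AB$. Let $\mathcal Z\subseteq\K^{2n^2}$ be the zero set of $\Psi$, which is nonempty, and let $g=2n^2-\dim\mathcal Z$.

\subsection{From the success rate to subspaces}

The next two lemmas follow the approach of~\cite{CM21,AKZ21} to bilinear maps. We use two standard facts about affine varieties over $\K$, where the degree of a variety is the sum of the degrees of its components.
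\begin{itemize}
\item A variety defined by $g$ polynomials of degree at most $d$ has degree at most $d^g$. This is B\'ezout's inequality~\cite[Chapter~8]{BCS97}.
\item A variety of degree $D$ and dimension $e$ has at most $DQ^e$ points with coordinates in a finite subfield $\F_Q$; see~\cite{BT12}.
\end{itemize}

\begin{lemma}\label{lem:codim}
We have $g\le4\log_q(1/\alpha)$.
\end{lemma}

\begin{proof}
Let $d$ bound the degree of $\Psi$. We choose linear combinations $f_1,\dots,f_g$ of the coordinates of $\Psi$ so that the zero set of $f_1,\dots,f_i$ has pure codimension $i$. This is possible by induction. For $i<g$, no component of that zero set lies in $\mathcal Z$. Since $\K$ is infinite, some combination $f_{i+1}$ vanishes identically on none of these components.

The zero set of $f_1,\dots,f_g$ contains $\mathcal Z$. By the two facts, for every finite subfield $\F_Q$,
\begin{equation}\label{eq:points}
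\Pr_{A,B\in\F_Q^{n\times n}}[\Psi(A,B)=0]\le(d/Q)^g .
\end{equation}
If $q\ge3$, then $2\le q^{3/4}$, so we may take $d\le q^{3/4}$ under either hypothesis. Then~\eqref{eq:points} gives $\alpha\le q^{-g/4}$.

Now let $q=2$, so that $\Psi$ is bilinear. Let $r(A)$ be the rank of the linear map $B\mapsto\Psi(A,B)$. Over $\F_2$ we have $\E[2^{-r(A)}]\ge\alpha$. A uniform matrix over $\F_4$ is $A_1+\zeta A_2$, where $\zeta\in\F_4\setminus\F_2$ is fixed and $A_1,A_2$ are independent and uniform over $\F_2$. Since $r(A_1+\zeta A_2)\le r(A_1)+r(A_2)$, the probability that $\Psi$ vanishes over $\F_4$ is
\[
\E\big[4^{-r(A_1+\zeta A_2)}\big]\ge\big(\E[4^{-r(A_1)}]\big)^2\ge\alpha^4 .
\]
By~\eqref{eq:points} with $d=2$ and $Q=4$, we get $\alpha^4\le2^{-g}$.
\end{proof}

\begin{lemma}\label{lem:tangent}
There are subspaces $U,V,W\subseteq\K^{n\times n}$, each of codimension at most $g$, such that the restriction of $\tr(ABC)$ to $U\times V\times W$ has tensor rank at most $2s$.
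\end{lemma}

\begin{proof}
Take a component of $\mathcal Z$ of codimension $g$ and a smooth point $z$ of it. Its tangent space $\mathcal T$ at $z$ has codimension $g$. Let $J$ be the Jacobian of $\Psi$ at $z$. We compute in the ring $\K[\sigma,\sigma']/(\sigma^2,\sigma'^2)$. For a polynomial map $f$, let $H_f(h,h')$ be the coefficient of $\sigma\sigma'$ in $f(z+\sigma h+\sigma'h')$. This is bilinear in $(h,h')$.

By smoothness, the component has a formal parametrization at $z$. That is, there is a power series map $\varphi(y)=z+y+(\text{higher terms})$ in $y\in\mathcal T$ with $\Psi\circ\varphi=0$. For $h,h'\in\mathcal T$ we have $\varphi(\sigma h+\sigma'h')=z+\sigma h+\sigma'h'+\sigma\sigma'h''$ for some vector $h''$. Applying $\Psi$ and comparing the coefficients of $\sigma$ and $\sigma\sigma'$ gives
\[
Jh=0,\qquad H_\Psi(h,h')+Jh''=0 .
\]
So $\rk J\le g$, and $H_\Psi$ maps $\mathcal T\times\mathcal T$ into the image of $J$. Define
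\[
U=\{A:(A,0)\in\mathcal T\},\quad V=\{B:(0,B)\in\mathcal T\},\quad
W=\{C:\tr(MC)=0\text{ for all }M\in\operatorname{im}J\}.
\]
Each has codimension at most $g$. For $h=(A,0)$ and $h'=(0,B)$ we have $H_\Psi(h,h')=H_\Phi(h,h')-AB$. Hence $\tr(ABC)=\tr(H_\Phi(h,h')\,C)$ on $U\times V\times W$.

It remains to bound the rank of $H_\Phi$, which we do by truncation as in~\cite{Str73}. On input $z+\sigma h+\sigma'h'$, each gate has a value $a+\sigma l(h)+\sigma'l(h')+\sigma\sigma'b(h,h')$, with $a$ constant, $l$ linear and $b$ bilinear. At a multiplication gate,
\[
b=a_1b_2+a_2b_1+l_1(h)l_2(h')+l_2(h)l_1(h').
\]
By induction, every $b$ is a linear combination of the $2s$ products introduced at the multiplication gates. So $\tr(H_\Phi(h,h')\,C)$ has tensor rank at most $2s$.
\end{proof}

\subsection{From subspaces to all inputs}

The generic change of bases in the next proof is in the spirit of algebraic shifting~\cite{Kal02} and of the normal forms used for border rank in~\cite{LM17}.

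\begin{lemma}\label{lem:embed}
Let $U,V,W\subseteq\K^{n\times n}$ have codimension at most $g$. Let $t=\lfloor\sqrt g\rfloor$, and suppose that $n'=n-2t\ge1$. Then there are linear maps $a\mapsto A\in U$, $b\mapsto B\in V$ and $c\mapsto C\in W$, defined on $\K^{n'\times n'}$, such that $\tr(ABC)=\tr(abc)$ for all $a,b,c$.
\end{lemma}

\begin{proof}
Let $E_{ij}$ denote the matrix units. For $S\subseteq[n]^2$ and invertible matrices $Q_1,Q_2$, consider the dimension of the span of $\{Q_1E_{ij}Q_2^{-1}:(i,j)\in S\}$ modulo $U$. It attains its maximum on a nonempty Zariski open set of pairs $(Q_1,Q_2)$. This maximum does not change when the rows or columns of $S$ are permuted, because permutation matrices can be absorbed into $Q_1$ and $Q_2$.

There are finitely many sets $S$, and $\mathrm{GL}_n(\K)^3$ is irreducible. So we can choose $Q_1,Q_2,Q_3$ such that all the maxima are attained by $(Q_1,Q_2)$ for $U$, by $(Q_2,Q_3)$ for $V$, and by $(Q_3,Q_1)$ for $W$. Replace the subspaces by $Q_1^{-1}UQ_2$, $Q_2^{-1}VQ_3$ and $Q_3^{-1}WQ_1$, which preserves $\tr(ABC)$. Now, modulo each subspace, the dimension spanned by a set of matrix units is invariant under row and column permutations.

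Order the $(t+1)^2>g$ cells of $[t+1]^2$ lexicographically. Modulo $U$, one of their matrix units is spanned by the preceding ones. Hence it is spanned by the units in $t$ other rows, together with $t$ other units in its own row. By invariance, this holds for \emph{every} unit, with \emph{any} $t$ other rows and \emph{any} $t$ other units in its row. The same argument applies to $V$ and $W$, and with rows and columns exchanged.

Split $[n]$ into consecutive blocks of sizes $t,n',t$, and let $(i,j)$ lie in the central block. For $U$ and $W$, use the first $t$ rows and the last $t$ cells of row $i$. For $V$, use the last $t$ columns and the first $t$ cells of column $j$. In each case we get an element of the subspace that equals $E_{ij}$ outside the chosen cells. Extending linearly gives maps of the form
\[
A=\begin{pmatrix}*&*&*\\0&a&*\\0&0&0\end{pmatrix}\in U,\qquad
B=\begin{pmatrix}0&*&*\\0&b&*\\0&0&*\end{pmatrix}\in V,\qquad
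C=\begin{pmatrix}*&*&*\\0&c&*\\0&0&0\end{pmatrix}\in W .
\]
These matrices are block upper triangular, so the diagonal blocks of $ABC$ are $0$, $abc$ and $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Let $n'=\max\{0,\,n-2\lfloor\sqrt g\rfloor\}$. Lemma~\ref{lem:codim} gives $n'\ge n-4\sqrt{\log_q(1/\alpha)}$. If $n'=0$, the rank bound is trivial. Otherwise, substitute the maps of Lemma~\ref{lem:embed} into the decomposition of Lemma~\ref{lem:tangent}. This shows that multiplication of $n'\times n'$ matrices has tensor rank at most $2s$ over $\K$.

This rank is at least $(n')^\omega$, and $\omega$ is the same over $\K$ as over $\F_q$~\cite[Chapter~15]{BCS97}. If $\alpha\ge q^{-n^2/64}$, then $n'\ge n/2$, so $2s\ge(n/2)^\omega\ge n^\omega/8$.
\end{proof}

\appendix

\section{Proof of the linear-time coding lemma}\label{app:codes}

We prove Lemma~\ref{lem:code} by Spielman's construction~\cite{Spi96}, using the decoder for general alphabets from~\cite{XH07}. We write $|e|$ for the Hamming weight of $e$.

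\paragraph{Expanders.}
For $k\ge1$, take $k$ columns with $32$ sockets each and $\lceil k/2\rceil$ rows with $64$ sockets each. Choose a random injection of the column sockets into the row sockets. Let $H_k$ be the $0/1$ matrix that records which rows and columns are adjacent.

Expose the $32j$ edges of a set of $j\le k/2$ columns one at a time. Each edge hits a row already hit with probability at most $128j/k$. So the probability that some $j$ columns have fewer than $28j$ neighbours is at most
\[
\binom kj2^{32j}(128j/k)^{4j}\le\big(2^{62}(j/k)^3\big)^j .
\]
Let $\mu=2^{-36}$. The sum over $1\le j\le\mu k$ is at most $\sum_j2^{-10j}j/k\le1/(900k)$.

We use one matrix $H_k$ for each $k$ that is a power of two, up to size $O(\ell)$, or has the form $\lceil\ell/2^i\rceil$. The reciprocals of these numbers sum to at most $5$. So with probability at least $0.99$, in all these matrices, every set $S$ of at most $\mu k$ columns has at least $28|S|$ neighbours. Assume this from now on. Counting edges shows that at least $24|S|$ rows are then adjacent to exactly one column of $S$. We call these rows \emph{unique}.

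\paragraph{Error reduction.}
Given $y=H_ke+f$ with $|e|,|f|\le\mu k/4$, we find $\hat e$ with $|e-\hat e|\le|f|/8$ as follows. Start with $\hat e=0$. While some column $v$ has at least $17$ neighbours at which the residual $y-H_k\hat e$ has the same nonzero value $a$, add $a$ to $\hat e_v$. Each step lowers the weight of the residual. Since all degrees are bounded, the procedure takes time $O(k)$ on every input.

If $\mu k<4$, then $e=f=0$ and there is nothing to prove. Otherwise, let $S$ be the support of $e-\hat e$. At a unique row outside the support of $f$, the residual equals the corresponding nonzero coordinate of $e-\hat e$. So, as long as $|S|\le\mu k$,
\[
24|S|-|f|\le|y-H_k\hat e|\le|y|\le32|e|+|f| ,
\]
which gives $|S|\le\mu k/2$. A step changes $|S|$ by at most one, so $|S|\le\mu k$ throughout. At termination, each column of $S$ has at most $16$ unique rows outside the support of $f$. Thus $24|S|-|f|\le16|S|$, as claimed. In particular, $\hat e=e$ when $f=0$.

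\paragraph{Rate $1/4$.}
For $k$ a power of two, define $G_k\colon\F^k\to\F^{4k}$ by $G_1x=(x,0,0,0)$ and
\[
G_kx=(x,\;w,\;H_{2k}w),\qquad\text{where }w=G_{k/2}H_kx .
\]
We show by induction that $\mu k/4$ errors can be corrected. For $k=1$ there are no errors. For larger $k$, let $(x',w',z')$ be the received word. Error reduction on $H_{2k}w'-z'$ recovers $w$ up to $\mu k/32$ errors. By induction we obtain $H_kx$. Error reduction on $H_kx'-H_kx$, with $f=0$, then gives $x$. Encoding and decoding take time $O(k)$.

\paragraph{High rate.}
Choose $r\ge1$ with $2^r\ge16/\eta$, and set $\rho=\mu/(4\cdot64^r)$. If $\ell<2^r$, then $\rho\ell<1$ and the identity map suffices. Otherwise, put $x_0=x$ and $x_{i+1}=H_{\lceil\ell/2^i\rceil}x_i$. Pad $x_r$ with zeros to a length $k\le4\ell/2^r$ that is a power of two, and define $Gx=(x,G_kx_r)$. This word has length at most $(1+\eta)\ell$.

Suppose that there are at most $\rho\ell\le\mu k/4$ errors. We first recover $x_r$ from the second part. Let $e_0$ be the error in the first part, and put $e_{i+1}=H_{\lceil\ell/2^i\rceil}e_i$. We obtain $e_r$ by applying the $r$ matrices to the received first part and subtracting $x_r$. For $i<r$ we have $|e_i|\le32^i\rho\ell\le\mu\ell/(4\cdot2^i)$. So error reduction with $f=0$ recovers $e_{r-1},\dots,e_0$ in turn, and hence $x$. \qed

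\end{document}
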